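\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Sb}{\overline{\mathcal{S}}}
\newcommand{\s}{\underline{s}}
\newcommand{\ar}{\underline{r}}
\newcommand{\aq}{\underline{q}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}

\title[The escaping set when all cycles are repelling]{The escaping set of an exponential map whose cycles are all repelling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
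 We prove that the escaping set of $f(z)=\exp(z)+a$ is connected whenever all
 periodic orbits of $f$ are repelling. This answers a question of Rempe. We also
 prove that, if $a$ does not escape, then every repelling periodic point is the
 landing point of a periodic dynamic ray.
\end{abstract}

\maketitle

\section{Introduction}
Let $a\in\C$, and let $f(z)=\exp(z)+a$ be the exponential map with singular
value $a$. We ask when its \emph{escaping set}
\[ I(f)=\{z\in\C: f^n(z)\to\infty\} \]
is connected. It is well known that an attracting or parabolic cycle rules this
out (see Proposition~\ref{prop:attracting}).

Rempe \cite{R2} discovered that $I(f)$ is connected for real $a>-1$, and Jarque
\cite{J} proved the same when $a$ is preperiodic. The most general result so far
is in \cite{R3}. It covers all $a\in I(f)$, as well as those $a$ that can be
reached from infinity by a curve of escaping points and have non-periodic kneading
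sequence. Whether a singular value in the Julia set always has such a curve is
not known. In the same paper, Rempe suggested that the absence of non-repelling
cycles should be enough; the problem is Question~7.54 in the survey \cite{BwR}.
We confirm this.

\begin{thm}[Connected escaping sets]\label{thm:main}
 Let $a\in\C$, and suppose that every periodic orbit of $f(z)=\exp(z)+a$ is
 repelling. Then $I(f)$ is connected.
\end{thm}

\begin{cor}[Characterization]\label{cor:main}
 If $f$ has no irrationally indifferent cycle, then $I(f)$ is connected if and
 only if the Julia set of $f$ is the whole plane.
\end{cor}

It is not enough to assume in Theorem~\ref{thm:main} that $a$ belongs to the
Julia set: Fu, Yang and Zhang \cite{FYZ} have shown that $I(f)$ is disconnected
when $f$ has an invariant Siegel disk of bounded type. We expect the same for
every irrationally indifferent cycle, but do not prove it. These are the only
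parameters for which the problem remains open.

Our proof requires rays landing at periodic points. Suppose that $a\notin I(f)$.
Rempe \cite{R1} showed that all periodic orbits, with at most one exception,
consist of landing points of periodic rays (see also \cite{BF2}), and conjectured
that the exception is never repelling. Benini and Lyubich \cite{BL} proved this
when the orbit of $a$ is bounded; the unbounded case is recorded as open in the
appendix of \cite{BeR}. We prove the conjecture in full.

\begin{thm}[Landing at repelling points]\label{thm:landing}
 Let $f(z)=\exp(z)+a$ with $a\notin I(f)$. Then every repelling periodic point of
 $f$ is the landing point of a periodic dynamic ray.
\end{thm}

Theorem~\ref{thm:landing} rests on a dichotomy. If the singular orbit grows at
most polynomially, an area count gives a potential at which all relevant pieces
of rays are short, and the pullback strategy of \cite{BL} applies. Otherwise the
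singular orbit makes long excursions in the imaginary direction. Each of these
yields a system of slits whose complement is invariant under the relevant inverse
branches, and we can use hyperbolic contraction as in \cite{SZ2}.

For Theorem~\ref{thm:main}, we follow \cite{J,R3} in studying a closed connected
set that separates $I(f)$. The curve to the singular value used there is replaced
by pairs of preperiodic rays with a common landing point. These are supplied by
Theorem~\ref{thm:landing} and the separation theorem of Benini and Fagella
\cite{BF1}.

\subsection*{Basic notation.}
We write $D(z,r)$ for the open disk of radius $r$ about $z$. Closures and
boundaries of plane sets refer to $\C$. The term \emph{preperiodic} includes
\emph{periodic}; \emph{strictly preperiodic} excludes it. We set
\[ a_n:=f^n(a),\qquad F(t):=e^t-1,\qquad L_k(z):=\Log(z-a)+2\pi i k, \]
and $L_u:=L_{u_0}\circ\dots\circ L_{u_{n-1}}$ for a word $u=u_0\dots u_{n-1}$ of
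integers. The map $f^n$ has no critical points and is a covering over
$\C\setminus\{a_0,\dots,a_{n-1}\}$.

\section{Dynamic rays}
Until the end of Section~\ref{sec:pairs}, we assume that $a\notin I(f)$.

An \emph{address} is a sequence $\s=s_0s_1\dots$ of integers. Addresses carry the
product topology and the lexicographic order, and $\sigma$ denotes the shift. We
write $u^\infty$ for the periodic address that repeats the word $u$, and $\Sq_M$
for the compact set of addresses with $|s_n|\le M$ for all $n$. An address is
\emph{exponentially bounded} if there is $T>0$ with $|s_n|\le F^n(T)$ for all $n$.
The following is due to Schleicher and Zimmer \cite{SZ1}; compare also
\cite[Section~2]{R1}.

\begin{prop}[Dynamic rays]\label{prop:rays}
 To every exponentially bounded address $\s$ belongs an injective curve
 $g_{\s}:(t_{\s},\infty)\to I(f)$, called a \emph{ray}, where $t_{\s}=0$ if $\s$
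 is bounded. These curves have the following properties.
 \begin{enumerate}
  \item[(a)] They are pairwise disjoint, and their vertical order near infinity is
   the order of their addresses. The preimage of $g_{\s}$ consists of the rays
   $g_{k\s}=g_{0\s}+2\pi ik$, $k\in\Z$, and $f(g_{k\s}(t))=g_{\s}(F(t))$.
  \item[(b)] There is $T_0=T_0(a)$ such that, if $T\ge T_0$ and
   $8\pi|s_n|\le F^n(T)$ for all $n\ge1$, then $t_{\s}\le T$ and
   \begin{equation}\label{eq:tail}
     |g_{\s}(t)-t-2\pi i s_0|\le 1\qquad\text{for } t>T.
   \end{equation}
   For fixed $T$, the point $g_{\s}(t)$ depends continuously on such $\s$ and $t$.
  \item[(c)] The map $(\s,t)\mapsto g_{\s}(t)$ is continuous on
   $\Sq_M\times(0,\infty)$ for every $M$.
 \end{enumerate}
\end{prop}

Part (b), in this form, can be read off from the construction
$g_{\s}(t)=\lim L_{s_0\dots s_{n-1}}(F^n(t))$. Indeed, under the stated conditions
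$L_{s_0}$ maps the closed unit disk about $F(t)+2\pi is_1$ into that about
$t+2\pi is_0$, with derivative at most $1/2$. Part (c) follows from (b) by lifting,
since no ray contains $a$. Note also that $g_{k\s}(t)=L_k(g_{\s}(F(t)))$ for
large $t$.

A ray is called (pre)periodic if its address is. It \emph{lands} at $z$ if
$g_{\s}(t)\to z$ as $t\to t_{\s}$. We use two further known results, namely
\cite[Theorem~1]{R1} and a special case of \cite[Theorem~C]{BF1}.

\begin{thm}[Periodic rays]\label{thm:known}
 \leavevmode
 \begin{enumerate}
  \item[(a)] Every periodic ray lands at a repelling or parabolic periodic point.
  \item[(b)] Suppose that $f$ has no parabolic cycle. Let $p\ge 1$, and let $\Gamma$
   be the union of the rays fixed by $f^p$ and their landing points. Then every
   component of $\C\setminus\Gamma$ contains exactly one fixed point of $f^p$.
 \end{enumerate}
\end{thm}

The next two lemmas will each be used more than once.

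\begin{lem}[Closing lemma]\label{lem:closing}
 Let $\mathcal A\subset\Sq_M$ be compact and nonempty, and let
 $\Psi:\mathcal A\to\mathcal A$ be continuous with
 $\sigma^p\circ\Psi=\operatorname{id}$ for some $p\ge1$. Then $\Psi$ has a periodic
 point.
\end{lem}
\begin{proof}
 There is $l$ such that the first $p$ entries of $\Psi(\s)$ depend only on the first
 $l$ entries of $\s$. So if two addresses share their first $m\ge l$ entries, then
 their images share the first $m+p$. By the pigeonhole principle, there are $\s$ and
 $q\ge1$ such that $\s$ and $\Psi^q(\s)$ share their first $l$ entries. Then
 $\Psi^{jq}(\s)$ converges to a fixed point of $\Psi^q$ as $j\to\infty$.
\end{proof}

Let $x$ be a repelling fixed point of $f^p$. A disk $D$ centered at $x$ is
\emph{adapted} if $f^p$ is injective on $\cl D$ and $f^p(D)\supset\cl D$; all
sufficiently small disks are. The iterates of the inverse branch
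$\phi:\cl D\to D$ of $f^p$ then converge uniformly to $x$.

\begin{lem}[Rays in an adapted disk]\label{lem:adapted}
 Let $D$ and $\phi$ be as above, and let $t>0$. Let $(\s^n)_{n\ge0}$ be bounded
 addresses with $\sigma^p(\s^{n+1})=\s^n$ and
 $g_{\s^n}([F^{-p}(t),t])\subset\cl D$ for all $n$. Then
 \[ g_{\s^{n+l}}(F^{-lp}(\tau))=\phi^l(g_{\s^n}(\tau))
    \qquad\text{for all } n,l\ge0 \text{ and } \tau\in[F^{-p}(t),t]. \]
\end{lem}
\begin{proof}
 Both sides are lifts of the same curve under $f^{lp}$, so it suffices to check
 $\tau=t$. By injectivity, $\phi(g_{\s^n}(t))=g_{\s^{n+1}}(F^{-p}(t))$. Hence the
 case $(n,l+1,t)$ follows from the case $(n+1,l,F^{-p}(t))$, and we conclude by
 induction on $l$.
\end{proof}

\section{Rays landing at periodic points}
In this section we prove Theorem~\ref{thm:landing}. Let $k\ge1$, and let $\varphi$
be a branch of $f^{-k}$ near $w$. It extends univalently to the largest disk about
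$w$ that omits $a_0,\dots,a_{k-1}$. Since $f$ is injective on the image, this image
contains no disk of radius greater than $\pi$. Koebe's one-quarter theorem gives
\begin{equation}\label{eq:koebe}
 |\varphi'(w)|\le\frac{4\pi}{\dist(w,\{a_0,\dots,a_{k-1}\})}.
\end{equation}

Our dichotomy comes from the familiar principle that a very close return of the
singular orbit creates an attracting cycle (compare \cite{LPS}).

\begin{lem}[Growth of the singular orbit]\label{lem:growth}
 At least one of the following holds.
 \begin{enumerate}
  \item[(i)] $|a_n|\le n^4$ for all large $n$.
  \item[(ii)] There are arbitrarily large $m$ with
   $|a_m|=\max_{j\le m}|a_j|\ge m^4$ and $|\im a_m|\ge|a_m|/2$.
 \end{enumerate}
\end{lem}
\begin{proof}
 Call $m$ a \emph{record} if $|a_m|=\max_{j\le m}|a_j|\ge m^4$. If (i) fails, there
 are arbitrarily large records. If $m$ is a large record and $\re a_m\ge|a_m|/2$,
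 then $|a_{m+1}|\ge2|a_m|$, so $m+1$ is also a record. As $a\notin I(f)$, there are
 therefore arbitrarily large records $m$ with $\re a_m<R/2$, where $R:=|a_m|$.

 Suppose that $\re a_m\le-R/2$. For $j<m$ we have $|f'|\le e|a_{j+1}-a|\le6R$ on
 $D(a_j,1)$. With $r:=(6R)^{-m}$, it follows that $f^m(D(a,r))\subset D(a_m,1)$, and
 hence
 \[ f^{m+1}(D(a,r))\subset D(a,e^{1-R/2}). \]
 If $m$ is large, then $e^{1-R/2}<r$, because $m\le R^{1/4}$. So the orbit of $a$ is
 bounded, a contradiction. Thus $|\re a_m|<R/2$, which gives (ii).
\end{proof}

\begin{prop}[Slow growth]\label{prop:slow}
 Theorem~\ref{thm:landing} holds in case {\rm(i)}.
\end{prop}
\begin{proof}
 Let $x$ be a repelling point of period $p$, and let $D=D(x,\delta)$ be an adapted
 disk with inverse branch $\phi$. Choose $\eps>0$ with
 $\phi(\cl D)\subset D(x,\delta-p\eps)$. Let $N$ be a large integer, and set
 \[ M:=N^2,\qquad \rho:=10\log N,\qquad \tau_k:=F^{-k}(\rho). \]
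 Implied constants below are independent of $N$. Since $\re a_j=\log|a_{j+1}-a|$,
 the half plane $\HH:=\{\re w>\rho/2\}$ contains none of $a_0,\dots,a_{2N}$. Write
 $d(w):=\re w-\rho/2$.

 For $1\le k\le2N$, an \emph{arc of level $k$} is a curve
 $g_{\s}([\tau_k,\tau_{k-1}])$ with $\sigma(\s)\in\Sq_M$. By \eqref{eq:tail}, it is
 contained in $\varphi(Q)$, where $\varphi$ is a branch of $f^{-k}$ on $\HH$ and
 \[ Q=\{w:\ \rho-1\le\re w\le F(\rho)+1,\ |\im w-2\pi s_k|\le1\}. \]
 Any two points of $Q$ are joined in $Q$ by a path with
 $\int|dw|/d(w)\le2\rho$. By \eqref{eq:koebe}, the arc has diameter at most
 $8\pi\rho$. Summing over the levels, we obtain
 \begin{equation}\label{eq:entries}
  |\im g_{\s}(\tau_k)-2\pi s_0|=O(N\log N)
  \qquad(\sigma(\s)\in\Sq_M,\ 0\le k\le2N).
 \end{equation}

 Call $k\in\{1,\dots,2N\}$ \emph{bad} if some arc of level $k$ meets $\cl D$ and has
 diameter at least $\eps$. We claim that there are only $O(\rho^2)$ bad levels. (A
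 related area count, inside a Siegel disk, appears in \cite{FYZ}.)

 Let $k$ be bad, with corresponding $\varphi$ and $Q$. There is a path in $Q$ as
 above whose image under $\varphi$ starts in $\cl D$ and ends when it first reaches
 distance $\eps/2$ from its starting point. This path contains a point $w_k$ with
 \[ r_k:=\tfrac14|\varphi'(w_k)|\,d(w_k)\ge\frac{\eps}{16\rho}. \]
 The point $z_k:=\varphi(w_k)$ lies in $D(x,\delta+\eps)$, and $r_k\le\pi$ by
 \eqref{eq:koebe}. By the one-quarter theorem, $f^k$ is injective on $D(z_k,r_k)$.
 On the other hand, $d(w_k)\ge\rho/2-1$ is large, so Koebe's distortion theorem gives
 $|\varphi(w_k+2\pi i)-z_k|<r_k/4$. Hence no iterate $f^l$ with $l>k$ is injective on
 $D(z_k,r_k/4)$.

 Consequently, if $k<l$ are bad and $r_k,r_l\in[r,2r)$, then $|z_k-z_l|\ge r/2$;
 otherwise $D(z_k,r_k/4)\subset D(z_l,r_l)$. So there are $O(r^{-2})$ bad levels with
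 $r_k\in[r,2r)$. The claim follows by summing over $r=2^j\eps/(16\rho)$, $j\ge0$.

 For large $N$ we can thus choose $k\in[N,2N-p]$ such that none of
 $k+1,\dots,k+p$ is bad. Set $t:=\tau_k$ and
 \[ \mathcal A:=\{\s\in\Sq_M: g_{\s}(t)\in\cl D\}. \]
 This set is compact. It is also nonempty for large $N$. Indeed, the landing point
 of $g_{0^\infty}$ has an iterated preimage in $D$, since $x$ is in the Julia set.
 So some ray with bounded address lands in $D$, and $t\le F^{-N}(10\log N)\to0$ as
 $N\to\infty$.

 For $\s\in\mathcal A$, there is a unique address $\Psi(\s)$ with
 $\sigma^p(\Psi(\s))=\s$ and
 \[ g_{\Psi(\s)}(\tau_{k+p})=\phi(g_{\s}(t)). \]
 This point and its first $p$ images lie in a bounded set that is independent of
 $N$. Applying \eqref{eq:entries} to the $p$ new entries, from the last to the first,
 we see that $\Psi(\s)\in\Sq_M$. Now follow $g_{\Psi(\s)}$ through its arcs of levels
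 $k+p,\dots,k+1$. Each in turn starts in $D$, and hence has diameter less than
 $\eps$. By the choice of $\eps$, we obtain
 \[ g_{\Psi(\s)}([F^{-p}(t),t])\subset D. \]
 In particular, $\Psi$ maps $\mathcal A$ to itself. It is continuous, because
 $\s\mapsto g_{\s}(\tau_{k+p})$ is an embedding of $\Sq_M$. By
 Lemma~\ref{lem:closing}, $\Psi$ has a periodic point $\s$, which is a periodic
 address. Lemma~\ref{lem:adapted}, applied to $\s^n=\Psi^n(\s)$, shows that $g_{\s}$
 lands at $x$.
\end{proof}

\begin{prop}[Vertical excursions]\label{prop:fast}
 Theorem~\ref{thm:landing} holds in case {\rm(ii)}.
\end{prop}
\begin{proof}
 Let $x$ be a repelling point of period $p$. Take a large $m$ as in (ii), and set
 $R:=|a_m|$ and $T:=R/(4m)$. Let $n\le m$ be minimal with $|\im a_n|\ge R/4+nT$, and
 set $H:=|\im a_n|$. Then $n\ge1$, and $|\im a_j|<H-T$ for $j<n$. We assume that
 $\im a_n=H$, the other case being symmetric.

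 Let $\gamma_n(y):=a_n+iy$ for $y\ge0$. The half plane $\{\im w>H-T\}$ can be pulled
 back univalently along $a_0,\dots,a_n$. So for $0\le j<n$ there is an arc
 $\gamma_j$ from $a_j$ to $\infty$ with $f\circ\gamma_j=\gamma_{j+1}$. Let
 $\gamma_{-1}(y)$, $y>0$, be a continuous logarithm of $\gamma_0(y)-a$. Its real part
 tends to $-\infty$ at one end and to $+\infty$ at the other. We claim that, with an
 absolute implied constant,
 \begin{equation}\label{eq:osc}
  \sup\im\gamma_j-\inf\im\gamma_j=O(m\log R)\qquad(-1\le j<n).
 \end{equation}

 The range $y\le1$ contributes $O(1)$. For $j\ge0$ this follows from
 \eqref{eq:koebe}. For $j=-1$ it follows from the distortion theorem, which bounds
 the oscillation of $\arg((\gamma_0(y)-a)/y)$, because $\gamma_0$ is the image of
 $\gamma_n$ under a map that is univalent on $D(a_n,T)$. The range $1\le y\le10R$
 contributes $O(\log R)$ by \eqref{eq:koebe}, as $\gamma_n(y)$ has distance at least
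 $y$ from $a_0,\dots,a_n$.

 Finally, $\gamma_{n-1}([10R,\infty))$ lies in a half strip of the form
 \[ \Sigma=\{w:\ \re w\ge\log(8R),\ |\im w-c|\le\pi\}. \]
 So it suffices to show that, for a branch $\varphi$ of $f^{-k}$ on such a half
 strip, $0\le k\le n$, the oscillation of $\im\varphi$ is at most
 $2\pi+O(k\log R)$. This is clear for $k=0$, so let $k\ge1$. We have
 $\re a_j\le\log(2R)$ for $j<n$. By \eqref{eq:koebe}, the image of
 $\Sigma\cap\{\re w\le9R\}$ has diameter $O(\log R)$. On $\Sigma\cap\{\re w\ge9R\}$,
 the map $\varphi$ consists of some $L_l$, which takes values in another half strip
 of the same form, followed by a branch of $f^{-(k-1)}$. Induction on $k$ now gives
 \eqref{eq:osc}.

 Since $m\le R^{1/4}$, we have $m\log R=o(T)$. Hence $\gamma_j\cap\gamma_n=\emptyset$
 for $0\le j<n$, provided $m$ is large. Applying iterates of $f$, we see that
 $\gamma_0,\dots,\gamma_n$ are pairwise disjoint. Therefore
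 \[ \Omega:=\C\setminus(\gamma_0\cup\dots\cup\gamma_n) \]
 is a simply connected domain. It contains every point whose orbit stays in
 $\{|\im z|<H\}$, and in particular the cycle of $x$.

 Let $x'$ be a point of this cycle, and let $\chi$ be the branch of $f^{-1}$ on
 $\Omega$ with $\chi(f(x'))=x'$. The connected set $\chi(\Omega)$ avoids all the
 curves $\gamma_{-1}+2\pi ik$. By \eqref{eq:osc}, it lies in $\{|\im z|\le H/2\}$ if
 $m$ is large. So it avoids $\gamma_n$. It also avoids
 $\gamma_0,\dots,\gamma_{n-1}$, whose images do not meet $\Omega$. Thus
 $\chi(\Omega)\subset\Omega$. Composing these maps, we obtain a branch
 $\psi:\Omega\to\Omega$ of $f^{-p}$ with an attracting fixed point at $x$. By the
 Schwarz lemma, $\psi^l\to x$ locally uniformly.

 Set $M:=H/10$, and choose $t$ such that \eqref{eq:tail} holds on
 $\Sq_M\times[t,\infty)$. For $\s\in\Sq_M$, the curve $g_{\s}([t,\infty))$ and its
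 images lie in $\{|\im z|<H\}$, so this curve is contained in $\Omega$. Each $\chi$
 maps it into a ray $g_{k\s}$ with $2\pi|k|\le H/2+1$, so that $k\s\in\Sq_M$. Hence
 there is a map $\Psi:\Sq_M\to\Sq_M$ with $\sigma^p\circ\Psi=\operatorname{id}$ and
 \[ \psi^l(g_{\s}(\tau))=g_{\Psi^l(\s)}(F^{-lp}(\tau))\qquad(l\ge0,\ \tau\ge t). \]
 (This holds for large $\tau$ by construction, and then for $\tau\ge t$ by uniqueness
 of lifts.) As before, $\Psi$ is continuous and has a periodic point $\s$, say of
 period $q$. Since $\psi^{lq}\to x$ uniformly on $g_{\s}([t,F^{pq}(t)])$, the ray
 $g_{\s}$ lands at $x$.
\end{proof}

This completes the proof of Theorem~\ref{thm:landing}.

\section{Ray pairs}\label{sec:pairs}
In this section we assume that all cycles of $f$ are repelling, and that $a$ is
neither escaping nor preperiodic. Exponential maps have no wandering domains or
Baker domains \cite{EL}, so the Julia set is $\C$ and the union of all rays is
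dense. By Theorem~\ref{thm:known}(a) and lifting, every preperiodic ray lands at a
preperiodic point.

We use the \emph{circle of addresses} $\Sb$ from \cite{RS}. It is obtained from the
order completion of the set of addresses by adding a point $\infty$. The shift
extends to an orientation-preserving covering $\sigma:\Sb\setminus\{\infty\}\to\Sb$,
and the added points are exactly $\infty$ and its iterated preimages. Exponentially
bounded addresses are dense in $\Sb$. All other elements of $\Sb$ will be called
\emph{rayless}; this property is preserved by $\sigma$.

A \emph{ray pair} $P$ consists of two preperiodic rays with a common landing point,
together with this point, the \emph{vertex} of $P$. Ray pairs with different
vertices are disjoint, and no $a_n$ lies on a ray pair. The image $f(P)$ is a ray
pair, and $f^{-n}(P)$ is a locally finite union of disjoint ray pairs. We shall use
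the elementary fact that two points separated by a locally finite union of ray pairs
are separated by a single ray pair contained in this union.

Each of the two \emph{sides} $V$ of $P$ corresponds to a closed arc
$\Sq(V)\subset\Sb$ between the two addresses of $P$; the rays in $V$ are those with
address in the interior of this arc. The side whose arc omits $\infty$ is the
\emph{inside} of $P$. The other side contains a left half plane. We write $P^+$ for
the side containing $a$, and $P^-$ for the other one.

Since $\cl{P^-}$ is simply connected and omits $a$, all branches of $f^{-1}$ are
defined on it, and their images omit a left half plane. This gives the following.
\begin{enumerate}
 \item[($*$)] The set $f^{-1}(P^-)$ is the union of the insides of the ray pairs in
  $f^{-1}(P)$. Each of them is mapped homeomorphically onto $P^-$, and $\sigma$ maps
  its arc homeomorphically onto $\Sq(P^-)$.
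\end{enumerate}

Suppose that $z$ lies on no ray pair; then neither does $f(z)$. Let $\Sq(z)$ be the
intersection of the arcs $\Sq(V)$ over all sides $V$ of ray pairs that contain $z$.
(This is the combinatorial counterpart of Schleicher's notion of the fiber of $z$.)
Finitely many such sides always have a ray in common, so $\Sq(z)\neq\emptyset$ by
compactness.

\begin{lem}[The sets $\Sq(z)$]\label{lem:fiber}
 We have $\sigma(\Sq(z)\setminus\{\infty\})\subset\Sq(f(z))$. If $\infty\in\Sq(z)$,
 then no ray pair separates $f(z)$ from $a$. Otherwise, $z$ lies inside some ray
 pair.
\end{lem}
\begin{proof}
 Let $\ar\in\Sq(z)\setminus\{\infty\}$, and let $P$ be a ray pair. If
 $f(z)\in P^-$, then $z$ lies inside a pair in $f^{-1}(P)$, and
 $\sigma(\ar)\in\Sq(P^-)$ by ($*$). If $f(z)\in P^+$, then $z$ lies inside none of
 these pairs. So $\ar$ is interior to none of their inside arcs, and
 $\sigma(\ar)\in\Sq(P^+)$. Finally, $\infty\in\Sq(z)$ means that $z$ lies inside no
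 ray pair, and then $f(z)\in P^+$ for all $P$.
\end{proof}

The next statement is the one for which we need Theorem~\ref{thm:landing}.

\begin{prop}[Separating the singular orbit]\label{prop:nonperiodic}
 For every $p\ge1$, some ray pair separates $a$ from $a_p$.
\end{prop}
\begin{proof}
 Set $h:=f^p$, and suppose that $h(a)\in P^+$ for every ray pair $P$. Let $\Gamma$ be
 as in Theorem~\ref{thm:known}(b), and let $\alpha$ be the fixed point of $h$ in the
 component of $\C\setminus\Gamma$ containing $a$. By Theorem~\ref{thm:landing}, a
 periodic ray lands at $\alpha$. As $\alpha\notin\Gamma$, its orbit under $h$
 consists of at least two rays. Near $\alpha$, the map $h$ permutes the sectors
 between these rays and fixes none of them. Let $P_0$ be the ray pair that bounds the
 sector containing $a$.

 \emph{Step 1: a nested sequence of ray pairs.} Given $P_n$, let $Y_n$ be the
 component of $h^{-1}(P_n^+)$ containing $a$. It is bounded by ray pairs in
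 $h^{-1}(P_n)$, and $\C\setminus\cl{Y_n}$ is the disjoint union of their minus sides.
 Let $P_{n+1}$ be the one among these pairs with $\alpha\in P_{n+1}^-$. We check that
 it exists, and that
 \begin{equation}\label{eq:nested}
  \cl{P_{n+1}^+}\subset P_n^+.
 \end{equation}
 Since $h(P_0)$ does not meet $P_0^+$, we have $Y_0\subset P_0^+$. Points of $P_0^+$
 near $\alpha$ are mapped to another sector, so $\alpha\notin\cl{Y_0}$. Thus $P_1$
 exists and $P_0\subset P_1^-$, which gives \eqref{eq:nested} for $n=0$. If
 \eqref{eq:nested} holds for $n-1$, then $\cl{Y_n}\subset Y_{n-1}\subset P_n^+$. So
 the connected set $\cl{P_n^-}$, which contains $\alpha$, avoids $\cl{Y_n}$. Hence
 $P_{n+1}$ exists and $\cl{P_n^-}\subset P_{n+1}^-$, as required.

 Let $Z_n$ be the closed strip between $P_n$ and $P_{n+1}$. Choose $n_0\ge1$ such
 that, for $n\ge n_0$, the strip $Z_n$ contains none of $a_0,\dots,a_{p-1}$, and
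 $P_n^+$ is either always or never the inside of $P_n$. We claim that
 $h:Z_{n+1}\to Z_n$ is a homeomorphism for $n\ge n_0$.

 Indeed, let $\chi$ be the branch of $h^{-1}$ on $Z_n$ with
 $\chi(P_{n+1})=P_{n+2}$. Then $\chi(Z_n)$ is the strip between $P_{n+2}$ and
 $\chi(P_n)$, and lies on the minus side of $P_{n+2}$. The connected set
 $\chi(Z_n\setminus P_n)$ is mapped into $P_n^+$ and contains $P_{n+2}\subset Y_n$,
 so it lies in $Y_n$. Thus $\chi(P_n)\subset\partial Y_n$ and
 $\alpha\in P_{n+2}^-\setminus\chi(Z_n)=\chi(P_n)^-$. This means that
 $\chi(P_n)=P_{n+1}$, proving the claim.

 These inverse branches combine to a holomorphic self-map $\psi$ of the domain
 $Z:=\bigl(\bigcup_{n\ge n_0}Z_n\bigr)\setminus P_{n_0}$, with $\psi(P_n)=P_{n+1}$
 for $n>n_0$.

 \emph{Step 2: the limit.} Let $\ar^n<\s^n$ be the addresses of $P_n$, where
 $n\ge n_0$. The map $h$ preserves orientation and, locally, sends the plus side of
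 $P_{n+1}$ to that of $P_n$. Hence $\sigma^p(\ar^{n+1})=\ar^n$ and
 $\sigma^p(\s^{n+1})=\s^n$. The rays in $Z_n$ are those with address between $\ar^n$
 and $\ar^{n+1}$ or between $\s^n$ and $\s^{n+1}$; in particular, their first entries
 are bounded. If $\ar^{n+1}$ and $\ar^{n+2}$ differed within their first $p$ entries,
 then $h(Z_{n+1})=Z_n$ would contain rays with arbitrarily large first entry. The
 same applies to $\s^{n+1}$ and $\s^{n+2}$. So there are words $u,v$ of length $p$
 with
 \[ \ar^{n+1}=u\,\ar^n\quad\text{and}\quad\s^{n+1}=v\,\s^n\qquad(n\ge n_0). \]
 Thus $\ar^n\to u^\infty$ and $\s^n\to v^\infty$, strictly monotonically and within
 some $\Sq_M$.

 The ray $g_{u^\infty}$ lands at a repelling fixed point $\beta$ of $h$. Let $D$ be an
 adapted disk at $\beta$, and choose $t$ with $g_{u^\infty}((0,t])\subset D$. For
 large $n$, the arc $g_{\ar^n}([F^{-p}(t),t])$ lies in $D$, and
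 Lemma~\ref{lem:adapted} shows that $\psi^l\to\beta$ on this arc. By the theorems of
 Montel and Vitali, $\psi^l\to\beta$ throughout $Z$. The same argument applies to
 $g_{v^\infty}$, which therefore also lands at $\beta$. So
 $E:=g_{u^\infty}\cup\{\beta\}\cup g_{v^\infty}$ is a ray pair or, if $u=v$, the
 closure of a single ray. It satisfies $h(E)=E\subset\Gamma$, and $E\subset P_n^+$
 for all $n$.

 \emph{Step 3: a contradiction.} Fix $n>n_0$, and let $V$ be the domain between $P_n$
 and $E$. The address of each ray in $V$ lies between $\ar^n$ and $u^\infty$ or
 between $\s^n$ and $v^\infty$, so it begins with $u$ or $v$. Since $E$ does not
 separate $a$ from $\alpha$, we have $a\in V$, and thus also $h(a)\in V$. The
 component $V'$ of $h^{-1}(V)$ containing $a$ lies in $Y_n$ and avoids $E$. Hence
 $V'\subset V$.

 Now $h:V'\to V$ is a covering over $V\setminus\{a_0,\dots,a_{p-1}\}$. It has infinite
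 degree, because no nonzero multiple of a small loop around $a$ has a closed lift.
 So a ray in $V$ has infinitely many preimage rays in $V$. But at most two of their
 addresses can begin with $u$ or $v$.
\end{proof}

\begin{prop}[Separating periodic points]\label{prop:periodic}
 Let $x$ be a periodic point, and let $z\notin I(f)$ with $z\ne x$. Then $x$ and $z$
 are separated by a ray pair whose vertex is strictly preperiodic.
\end{prop}
\begin{proof}
 We first show that some ray pair separates $x$ from $a$. The first return map at $x$
 acts injectively on the preperiodic rays landing there and preserves their cyclic
 order. So these rays are periodic with a common period, and some iterate $h$ of $f$
 fixes all of them, as well as $x$. By Proposition~\ref{prop:nonperiodic}, there is a
 ray pair $P$ with $h(a)\in P^-$. If $x\in P^-$, we are done. If $x\in P^+$, then
 $h^{-1}(P)$ separates $x$ from $a$, and we are also done.

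 Otherwise $x$ is the vertex of $P$. Take a disk about $x$ that meets no pair in
 $h^{-1}(P)$ other than $P$. As $h$ fixes both rays of $P$, this disk contains a
 point $x'$ with $x',h(x')\in P^+$. Some pair in $h^{-1}(P)$ separates $x'$ from $a$.
 It is different from $P$, and hence also separates $x$ from $a$.

 Now let $p$ be the period of $x$, and write $x_j:=f^j(x)$, with indices modulo $p$.
 For each $j$, choose a ray pair separating $x_j$ from $a$. Let $G$ be the union of
 the forward orbits of these pairs; this is a finite union of ray pairs. Remove from
 $G$ those with vertex $x_j$, and let $U^j$ be the complementary component of the
 remainder that contains $x_j$. Then $U^j$ is bounded by finitely many disjoint ray
 pairs, and $\cl{U^j}$ is simply connected and omits $a$.

 Let $\chi_j$ be the branch of $f^{-1}$ on $\cl{U^{j+1}}$ that takes $x_{j+1}$ to
 $x_j$. Suppose that $\chi_j(U^{j+1})$ meets a ray pair $Q\subset G$. Then
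 $f(Q)\subset G$ meets $U^{j+1}$, so it has vertex $x_{j+1}$ and is contained in
 $U^{j+1}$. Thus $Q=\chi_j(f(Q))$ has vertex $x_j$. This shows that
 $\chi_j(U^{j+1})\subset U^j$.

 With $U:=U^0$, we obtain a branch $\psi:\cl U\to\cl U$ of $f^{-p}$ with
 $\psi(U)\subset U$ and $\psi(x)=x$. Hence $\psi^n\to x$ locally uniformly on $U$.
 The domain $U_n:=\psi^n(U)$ is bounded by ray pairs with vertices $\psi^n(y)$, where
 $y$ runs through the vertices in $\partial U$. If $\psi^n(y)$ were periodic for all
 $n$, then $\psi^m(y)=y$ for some $m\ge1$. Since $y$ is repelling, points of $U$ near
 $y$ would then converge to $y\neq x$ under iteration of $\psi^m$, which is
 impossible. So, for large $n$, all vertices in $\partial U_n$ are strictly
 preperiodic, and their preperiods tend to infinity with $n$. In particular,
 $\cl{U_{n_1}}\subset U$ for some $n_1$.

 Suppose that $z\in\cl{U_n}$ for all $n$. Then $f^{np}(z)\in\cl{U_{n_1}}$ and
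 $z=\psi^n(f^{np}(z))$ for all $n$. As $z\notin I(f)=I(f^p)$, infinitely many of the
 points $f^{np}(z)$ lie in one compact subset of $U$. This gives $z=x$, a
 contradiction. So, for all large $n$, a ray pair in $\partial U_n$ separates $x$
 from $z$.
\end{proof}

\begin{cor}[Non-escaping continua]\label{cor:continua}
 A nondegenerate continuum $K\subset\C\setminus I(f)$ contains no preperiodic point.
\end{cor}
\begin{proof}
 We first note that $f$ is injective on every such continuum. Each component of
 $\C\setminus f(K)$ contains a ray and hence is unbounded. So there is a branch of
 $f^{-1}$ on $f(K)$, and its composition with $f$ is a translation on the connected
 set $K$. It follows that all iterates of $f$ are injective on $K$.

 Suppose that $K$ contains a preperiodic point. Replacing $K$ by an image, we may
 assume that it contains a periodic point $x$. By Proposition~\ref{prop:periodic},
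 $K$ meets a ray pair with strictly preperiodic vertex $y$, and so $y\in K$. Choose
 $n\ge1$ with $f^n(x)=x$ and $f^{2n}(y)=f^n(y)$. Then $f^n$ is not injective on the
 continuum $K\cup f^n(K)$, a contradiction.
\end{proof}

\begin{prop}[Addresses of the singular value]\label{prop:singular}
 No element of $\Sq(a)$ is rayless.
\end{prop}
\begin{proof}
 Let $\ar\in\Sq(a)$. If $\sigma^{p-1}(\ar)=\infty$ for some $p\ge1$, then no ray pair
 separates $a_p$ from $a$ by Lemma~\ref{lem:fiber}, contrary to
 Proposition~\ref{prop:nonperiodic}. So $\ar$ is an address. Suppose that it is not
 exponentially bounded.

 As in \cite{SZ2,RS}, we use the intervals $J_k:=(k\ar,(k+1)\ar)$, $k\in\Z$. On each
 of them, $\sigma$ is injective and preserves cyclic order. Every bounded address has
 an \emph{itinerary}, the sequence of these intervals visited by its orbit. By ($*$),
 the inside arc of a ray pair contains no $k\ar$. Hence the two addresses of a ray
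 pair have the same itinerary.

 Conversely, we claim that periodic rays $g_{\s}$ and $g_{\s'}$ with the same
 itinerary land together. Otherwise, by Proposition~\ref{prop:periodic}, they are
 separated by a ray pair with strictly preperiodic vertex. Its addresses $\aq,\aq'$
 are linked with $\s,\s'$ on the circle. So all four lie in one interval $J_k$, and
 their images under $\sigma$ are again linked. By induction, all four have the same
 itinerary. Choose $n\ge1$ with $\sigma^n(\s)=\s$ and
 $\sigma^{2n}(\aq)=\sigma^n(\aq)$. Then $\aq$ and $\sigma^n(\aq)$ have the same
 itinerary and the same image under $\sigma^n$, so they are equal. Thus the vertex is
 periodic, and this contradiction proves the claim.

 We now construct rays that violate the claim. Let $T$ be large in terms of $|a|$ and
 $|r_0|$, and let $n\ge1$ be minimal with $|r_n|>F^n(T)$. Set $u:=r_0\dots r_{n-1}$,
 and choose $k\in\{r_n-1,r_n\}$ such that the words $v:=uk$ and $w:=u(k+1)$ satisfy
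 $v^\infty<\ar<w^\infty$. Note that neither $k$ nor $k+1$ occurs in $u$. On the
 compact set of all infinite concatenations of $v$ and $w$, define
 \[ \Psi(\s):=\begin{cases} v\,\s&\text{if }\s>\ar,\\ w\,\s&\text{if }\s<\ar.\end{cases} \]
 This map is continuous and has no fixed point. By Lemma~\ref{lem:closing} it has a
 cycle, which must contain addresses beginning with $v$ and addresses beginning with
 $w$.

 The cycle lies in the interval $(v\ar,w\ar)$, which $\sigma^n$ maps onto $J_k$. For
 $j<n$, all addresses in the image of this interval under $\sigma^j$ have entry $k$
 or $k+1$ in position $n-j$, whereas every $l\ar$, $l\in\Z$, has entry $r_{n-j-1}$
 there. So each of these images lies in a single $J_l$. Since $\sigma^{n+1}$ permutes
 the cycle, all its elements have the same itinerary.

 It remains to see that the corresponding rays do not all land together. Let
 $\HH:=\{\re z\ge|a|+2\}$. The sets $L_k(\HH)$ and $L_{k+1}(\HH)$ are disjoint, and
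 their points satisfy $|\im(z-a)|\ge F^n(T)$. Applying $L_{r_{n-1}},\dots,L_{r_0}$ in
 turn, we obtain points with real parts at least $F^{n-1}(T)-1,\dots,T-1$. So $L_v$
 and $L_w$ are holomorphic maps of $\HH$ into itself, with derivative at most $1/2$.
 If $b$ is a finite concatenation of $v$ and $w$, then $L_b$ contracts $\HH$ and
 pulls the tail of $g_{b^\infty}$ back along this ray. So the ray lands at the fixed
 point of $L_b$. The image of this point under $f^n$ lies in $L_k(\HH)$ if $b$ begins
 with $v$, and in $L_{k+1}(\HH)$ if $b$ begins with $w$. Hence our cycle of rays has
 at least two landing points, which is the desired contradiction.
\end{proof}

\begin{prop}[Rayless addresses]\label{prop:rayless}
 If $z$ lies on no ray pair, then $\Sq(z)$ has at most one rayless element.
\end{prop}
\begin{proof}
 Suppose that $\ar\ne\ar'$ are rayless elements of $\Sq(z)$, with $\ar\neq\infty$. If
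 $\infty\in\Sq(z)$, then $\sigma(\ar)\in\Sq(f(z))=\Sq(a)$ by Lemma~\ref{lem:fiber},
 contrary to Proposition~\ref{prop:singular}. So $z$ lies inside a ray pair, and by
 ($*$), $\sigma(\ar)$ and $\sigma(\ar')$ are distinct rayless elements of
 $\Sq(f(z))$. Repeating this argument, we find that $\ar$ and $\ar'$ are addresses
 that differ in infinitely many positions, and that $\sigma^n(\ar)$ and
 $\sigma^n(\ar')$ lie in the inside arc of a common ray pair for every $n$.

 Fix $\s\in\Sq(a)$. By ($*$), no address $k\s$ lies strictly between $\sigma^n(\ar)$
 and $\sigma^n(\ar')$. If $r_n\ne r_n'$, it follows that $|r_n-r_n'|=1$ and that $\s$
 lies weakly between $\sigma^{n+1}(\ar)$ and $\sigma^{n+1}(\ar')$. If $n'$ is the next
 position at which $\ar$ and $\ar'$ differ, we conclude that $|r_m-s_{m-n-1}|\le1$ for
 $n<m\le n'$. Hence
 \[ |r_m|\le1+\max_{j<m}|s_j|\qquad\text{for all large }m. \]
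 By Proposition~\ref{prop:singular}, $\s$ is exponentially bounded. So $\ar$ is too, a
 contradiction.
\end{proof}

\section{Proof of the Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 The escaping set is connected if $a\in I(f)$ by \cite{R3}, and if $a$ is preperiodic
 by \cite{J}. So we may work under the assumptions of Section~\ref{sec:pairs}.

 Suppose that $I(f)$ is disconnected. As for any disconnected subset of the plane,
 there is then a closed connected set $A\subset\C\setminus I(f)$ that separates two
 points of $I(f)$ \cite[Lemma~3.1]{R3}. By the boundary bumping theorem, every point
 of $A$ lies in a nondegenerate subcontinuum of $A$. Corollary~\ref{cor:continua}
 shows that $A$ is disjoint from all ray pairs. Fix $z\in A$.

 Every component of $\C\setminus A$ contains a ray. Let $\mathcal E$ be the set of
 addresses of the rays in one such component, and let $\mathcal E'$ be the set of all
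 other exponentially bounded addresses. Both sets are nonempty, and their closures
 cover $\Sb$. Let $\mathcal B$ be the intersection of these closures.

 First, $\mathcal B\subset\Sq(z)$. Indeed, if $\ar\notin\Sq(z)$, then $\ar$ is interior
 to $\Sq(V)$ for some side $V$ of a ray pair with $z\notin V$. The connected set $V$ is
 disjoint from $A$ and contains all rays with address near $\ar$. So
 $\ar\notin\mathcal B$.

 Second, all elements of $\mathcal B$ are rayless. Let $\ar$ be exponentially bounded.
 Choose $T\ge T_0$ with $8\pi(|r_n|+1)\le F^n(T)$ for all $n\ge1$, and let
 $t>\max(T,\re z+3)$. Let $D$ be a disk of radius at most $1$ about $g_{\ar}(t)$ that
 is disjoint from $A$. Let $\ar^\pm$ be obtained by adding $\pm1$ to the $n$-th entry
 of $\ar$. For large $n$, we have $g_{\ar^\pm}(t)\in D$ by
 Proposition~\ref{prop:rays}(b). Then
 \[ g_{\ar^-}([t,\infty))\cup D\cup g_{\ar^+}([t,\infty)) \]
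 contains an arc that tends to infinity along these two rays. This arc avoids $A$ and
 lies in the half plane $\{\re w\ge t-2\}$. The side of the arc that is contained in
 this half plane omits $z$, and hence is disjoint from $A$. It meets every ray with
 address in $(\ar^-,\ar^+)$. So all these rays lie in one component of
 $\C\setminus A$, and $\ar\notin\mathcal B$.

 Finally, pick $\s\in\mathcal E$ and $\s'\in\mathcal E'$. Each of the two closed arcs
 of $\Sb$ between $\s$ and $\s'$ is connected, so it meets $\mathcal B$, necessarily
 in an interior point. Thus $\Sq(z)$ has two rayless elements. This contradicts
 Proposition~\ref{prop:rayless}.
\end{proof}

For completeness, we close with the well-known fact in the opposite direction that
was quoted in the introduction.

\begin{prop}[Attracting and parabolic cycles]\label{prop:attracting}
 If $f(z)=\exp(z)+a$ has an attracting or parabolic cycle, then $I(f)$ is
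 disconnected.
\end{prop}
\begin{proof}
 The singular value lies in a component $U$ of the immediate basin, of period $p$
 say. The set $f^{-1}(U)$ is connected and contains a left half plane, and
 $f^{p-1}:U\to f^{-1}(U)$ is a covering away from finitely many points. Lifting a
 suitable half line, we find an arc $\gamma\subset U$ from $a$ to infinity. The set
 $f^{-1}(\gamma)$ contains no escaping points, and it separates every $z\in I(f)$ from
 $z+2\pi i\in I(f)$.
\end{proof}

If $f$ has no irrationally indifferent cycle, then its Julia set is the plane exactly
when all cycles are repelling \cite{EL}. So Theorem~\ref{thm:main} and
Proposition~\ref{prop:attracting} together prove Corollary~\ref{cor:main}.

\end{document}
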